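# The square-root law in Erdős's problem on polynomials with zeros on the unit circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a sequence $(z_k)$ on the unit circle let $M_n=\max_{|z|=1}\prod_{k\le n}|z-z_k|$. Erdős asked how fast $\max_{n\le N}M_n$ must grow. We show that the exact order is $\sqrt N$. For every sequence, the geometric mean of $M_1,\dots,M_N$ exceeds $\frac12\sqrt N$, and there is a sequence with $M_n\asymp\sqrt n$ for all $n$.

## 1. Introduction

Let $z_1,z_2,\dots$ be points of the unit circle, not necessarily distinct, and put
$$p_n(z)=\prod_{k=1}^n(z-z_k),\qquad M_n=\max_{|z|=1}|p_n(z)|.$$
A single $M_n$ can equal $2$, as $z^n-1$ shows. Erdős [5] conjectured that $(M_n)$ is nevertheless always unbounded, and asked how fast $\max_{n\le N}M_n$ must tend to infinity. See also Problem 4.1 in Hayman's collection [8], Problem 119 in [4], and the account in [10, §2].

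### Previous results

*Lower bounds.* Wagner [14] proved that $(M_n)$ is unbounded. Beck [2] proved that $\max_{n\le N}M_n>N^c$ for an absolute constant $c>0$. Erdős's further question, whether $\sum_{n\le N}M_n>N^{1+c}$, was settled in July 2026 with AI assistance (see [4, 15]). The bound obtained, credited to Korsky and GPT, is
$$\sum_{n\le N}M_n\gg N^{5/4}/\sqrt{\log N}.$$
(I quote this bound and its attribution from memory.) It gives the exponent $1/4$ for the maximum.

*Upper bounds.* Erdős observed that the van der Corput sequence has $M_n\le n+1$. Linden [9] constructed a sequence with $M_n\ll n^{1-\delta}$ for some $\delta>0$. I know of no later improvement.

### New results

**Theorem 1.** For every sequence on the unit circle and every $N\ge1$,
$$\prod_{n=1}^N M_n\ \ge\ 2^{-N}(N+1)^{(N+1)/2}.$$
In particular, $\displaystyle\max_{n\le N}M_n\ge\frac1N\sum_{n\le N}M_n\ge\frac12\sqrt{N+1}$.

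**Theorem 2.** There are constants $c,C>0$ and a sequence of distinct points on the unit circle such that
$$c\sqrt n\ \le\ |p_n(z_{n+1})|\ \le\ M_n\ \le\ C\sqrt n\qquad\text{for all }n\ge1 .$$

Thus the least possible orders of $\max_{n\le N}M_n$ and $\sum_{n\le N}M_n$ are exactly $N^{1/2}$ and $N^{3/2}$. One infinite sequence attains both for all $N$. We do not determine the best constants.

Theorem 1 also applies to interpolation. For a sequence of distinct nodes, let $\Lambda_n$ be the sup-norm operator norm of Lagrange interpolation at the first $n$ nodes.

**Corollary 3.** For every sequence of distinct nodes on the unit circle, or in $[-1,1]$,
$$\Big(\prod_{n=1}^N(1+\Lambda_n)\Big)^{1/N}\ge\frac14\sqrt{N+1}.$$

So no nested system of nodes on these sets has $\Lambda_n=o(\sqrt n)$. Pouchol [13] recently proved a square-root obstruction on more general sets, but only for Leja and $\tau$-Leja sequences.

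### Method

A related work is the analysis of greedy sequences by López-García and Miña-Díaz [11], which builds on [12]. They split the first $N$ points into regular polygons according to the binary digits of $N$. The individual potentials oscillate with the digits, but their sum, the energy, stays close to that of one regular $N$-gon. For the logarithmic kernel, greedy means $|p_n(z_{n+1})|=M_n$, and [11, Theorem 1.1] reads
$$\prod_{n<N}M_n=N^{N/2}e^{-NR_N/2},$$
where $R_N$ is a bounded function of the digits of $N$. The exponent $1/2$ appears here too, although the greedy $M_n$ oscillate between $2$ and $n+1$.

For Theorem 1 we prove a lower bound of similar form for an arbitrary sequence, by ordering a regular polygon greedily against that sequence.

For Theorem 2 we also use a decomposition into polygons of geometrically growing size, but with Fibonacci numbers in place of powers of two. For a Fibonacci polygon traversed by the golden rotation, the potential at every time is, up to $O(1)$, a fixed function minus a translate of that function. We perturb the earlier polygons so that they cancel the fixed function. Only the translate remains, and its maximum does not depend on the time.

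Theorem 2 uses two published results. The first is itself proved by a digit decomposition, with Fibonacci digits.

**Theorem A** (Grepstad, Kaltenböck and Neumüller [7]). For $\alpha=(\sqrt5-1)/2$,
$$\liminf_{l\to\infty}\prod_{k=1}^l|2\sin\pi k\alpha|>0.$$

No factor vanishes, so these products are bounded below by a positive constant for all $l\ge0$.

**Theorem B** (Beck and Fiala [3]). If every column of a finite real matrix $B$ has $\ell^1$-norm at most $A$, then there is a vector $\varepsilon$ with entries $\pm1$ such that $\|B\varepsilon\|_\infty\le2A$.

Throughout, $\mathbb T=\mathbb R/\mathbb Z$, $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\mathbb Z$. We write
$$L(x)=\log|1-e(x)|=\log|2\sin\pi x|.$$

## 2. The lower bound

The following lemma is a circle analogue of a consequence of the Erdős–Turán inequality for two adjacent fundamental polynomials [6]. A similar two-point averaging is used by Andrievskii and Nazarov [1].

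**Lemma 4.** Let $Y$ be a finite set of at least two points of the unit circle, and let $|z|=1$. Then some $y\in Y$ satisfies
$$\prod_{y'\in Y\setminus\{y\}}|z-y'|\ \ge\ \frac12\prod_{y'\in Y\setminus\{y\}}|y-y'|.$$

*Proof.* If $z\in Y$, take $y=z$. Otherwise write $z=e(x)$ with $a<x<b<a+1$, where $e(a)$ and $e(b)$ are consecutive points of $Y$. Write $x=\theta a+(1-\theta)b$. Since $L$ is concave on $(0,1)$, the function
$$f(u)=\sum_{y'\in Y\setminus\{e(a),e(b)\}}\log|e(u)-y'|$$
is concave on $[a,b]$.

Let $D_a$ and $D_b$ be the values of $\log\prod_{y'\ne y}\big(|z-y'|/|y-y'|\big)$ at $y=e(a)$ and $y=e(b)$. Since $\sin\theta u\ge\theta\sin u$ for $0\le u\le\pi$,
$$D_a=f(x)-f(a)+\log\frac{\sin\pi\theta(b-a)}{\sin\pi(b-a)}\ge f(x)-f(a)+\log\theta .$$
Likewise $D_b\ge f(x)-f(b)+\log(1-\theta)$. By concavity,
$$\theta D_a+(1-\theta)D_b\ge\theta\log\theta+(1-\theta)\log(1-\theta)\ge-\log2 .$$
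So one of $D_a,D_b$ is at least $-\log 2$. ∎

*Proof of Theorem 1.* Start with the set of $(N+1)$-th roots of unity. For $i=1,\dots,N$ in turn, apply Lemma 4 to the remaining set and the point $z_i$. Call the selected point $\omega_i$ and remove it. Let $\omega_{N+1}$ be the last point left. Then
$$\prod_{k>i}|\omega_k-z_i|\ge\frac12\prod_{k>i}|\omega_k-\omega_i|\qquad(1\le i\le N).$$
Multiplying these inequalities gives
$$\prod_{n=1}^NM_n\ge\prod_{n=1}^N|p_n(\omega_{n+1})|=\prod_{i<k}|\omega_k-z_i|\ge2^{-N}\prod_{i<k}|\omega_k-\omega_i|=2^{-N}(N+1)^{(N+1)/2}.$$
The second assertion follows from the inequality of arithmetic and geometric means. ∎

*Proof of Corollary 3.* On the circle, $p_n$ is $z^n$ minus its interpolant at $z_1,\dots,z_n$. Hence $M_n\le1+\Lambda_n$, and Theorem 1 applies.

For nodes $\cos\theta_k\in[-1,1]$, consider the sequence $e^{i\theta_1},e^{-i\theta_1},e^{i\theta_2},e^{-i\theta_2},\dots$. It has
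$$|p_{2n}(e^{i\theta})|=2^n\prod_{k\le n}|\cos\theta-\cos\theta_k|.$$
The Chebyshev polynomial $T_n$ minus its interpolant is $2^{n-1}\prod_{k\le n}(x-\cos\theta_k)$. Hence $M_{2n}\le2(1+\Lambda_n)$ and $M_{2n+1}\le4(1+\Lambda_n)$. As $M_1=2$, Theorem 1 gives
$$2\cdot8^N\prod_{n\le N}(1+\Lambda_n)^2\ge2^{-2N-1}(2N+2)^{N+1}.$$
Since $2N+2\ge4$, the product is at least $((N+1)/16)^N$. ∎

## 3. Smoothing

The rest of the paper proves Theorem 2. In Sections 3–6, $C$ and all implied constants are absolute.

### The regularized kernel

For an integer $q\ge2$ put
$$L_q(x)=\tfrac12\log\big(4\sin^2\pi x+q^{-2}\big)\ \ge L(x).$$
Define $\gamma_q$ by $2\sinh\gamma_q=1/q$, and let $r=e^{-2\gamma_q}$. Then $1/(4q)\le\gamma_q\le1/(2q)$ and
$$L_q(x)=\log|1-re(x)|+\gamma_q .$$
Thus $L_q-\gamma_q$ is a Poisson average of $L$. For a sum $\mu$ of $n$ unit point masses on $\mathbb T$, it follows that
$$\max L*\mu\ \le\ \max L_q*\mu\ \le\ \max L*\mu+\frac n{2q}.\tag{1}$$

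Since $|1-re(x)|\asymp\|x\|+1/q$, we have
$$|L_q^{(i)}(x)|\le C(\|x\|+1/q)^{-i}\qquad(i=1,2,3).\tag{2}$$
In particular, for $|s|\le1/q$,
$$L_q(x+s)=L_q(x)+sL_q'(x)+O\big((1+q\|x\|)^{-2}\big).\tag{3}$$
These error terms have bounded sum when $x$ runs over $q$ equally spaced points.

The potential of the regular $q$-gon is
$$E_q(x):=\sum_{k=0}^{q-1}L_q(x-k/q)=\log|1-r^qe(qx)|+q\gamma_q .$$
Since $r^q\le e^{-1/2}$,
$$\|E_q\|_\infty\le C,\qquad\|E_q'\|_\infty\le Cq.\tag{4}$$

### A seminorm on measures

Let $\Gamma(x)=-\sum_{m\ne0}e(mx)/(4\pi^2m^2)$. Then $\Gamma''=\delta_0-1$ on $\mathbb T$ and $\|\Gamma\|_\infty=1/12$. For a finite signed measure $\nu$ put
$$[\nu]=\|\Gamma*\nu\|_\infty .$$
We have $L_q*\nu=L_q''*\Gamma*\nu+\gamma_q\nu(\mathbb T)$. So (2) gives
$$\|L_q*\nu\|_\infty\le Cq[\nu]+\frac{|\nu(\mathbb T)|}q,\qquad\|L_q'*\nu\|_\infty\le Cq^2[\nu].\tag{5}$$

For $H\ge2$, let $J_H$ be the Jackson kernel: the multiple of $(\sin\pi bx/\sin\pi x)^4$ with integral $1$, where $b=\lfloor H/4\rfloor+1$. It is an even nonnegative trigonometric polynomial of degree at most $H/2$, and
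$$J_H(x)\le CH(1+H\|x\|)^{-4}.$$

**Lemma 5.** Let $\nu$ be a positive measure giving mass at most $2$ to every half-open arc of length $1/H$. Then
$$\nu(\mathbb T)\le CH,\qquad\|J_H*\nu\|_\infty\le CH,\qquad[\nu-J_H*\nu]\le C/H.$$

*Proof.* The first two bounds follow by covering $\mathbb T$ with such arcs. Let $g=\Gamma*\nu$, so that $g''=\nu-\nu(\mathbb T)\,dx$. For $|y|\le1/2$, the total variation of $g''$ on an arc of length $2|y|$ is at most $C(1+H|y|)$. Therefore
$$|g(x+y)+g(x-y)-2g(x)|\le C|y|(1+H|y|).$$
Integrating against the even kernel $J_H(y)$ gives $\|g-J_H*g\|_\infty\le C/H$. ∎

## 4. Fibonacci polygons

Let $F_1=F_2=1$, $F_3=2,\dots$ be the Fibonacci numbers. For $q=F_i\ge2$ put $\alpha_q=F_{i-1}/F_i$. Then $|\alpha-\alpha_q|\le q^{-2}$. If $q'$ is the next Fibonacci number, then $3/2\le q'/q\le2$ and $|\alpha_q-\alpha_{q'}|=1/(qq')$.

When $q$ is understood, write $y_k=k\alpha_q\in\mathbb T$. The points $y_0,\dots,y_{q-1}$ are the multiples of $1/q$ in some order. Define
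$$\lambda_{q,t}=\sum_{0\le k<t}\delta_{y_k}\quad(0\le t\le q),\qquad \sigma_q=\frac1q\sum_{t=1}^q\lambda_{q,t}=\sum_{k=0}^{q-1}\Big(1-\frac kq\Big)\delta_{y_k},$$
and put
$$\Phi_q=L_q*\sigma_q .$$

The measure $\sigma_q$ minus its translate by $y_t$ has mass $1-t/q$ at $y_k$ for $0\le k<t$, and mass $-t/q$ at $y_k$ for $t\le k<q$. This gives the basic identity
$$L_q*\lambda_{q,t}(x)=\Phi_q(x)-\Phi_q(x-y_t)+\frac tqE_q(x).\tag{6}$$

We first show that the measures $\sigma_q$ at different scales are compatible.

**Lemma 6.** For Fibonacci numbers $q'>q\ge2$ we have $[\sigma_{q'}-\sigma_q]\le C/q$.

*Proof.* By summing a geometric series, we may assume that $q$ and $q'$ are consecutive. Lemma 5 with $H=q$ applies to both measures. So it suffices to bound $[J_q*(\sigma_{q'}-\sigma_q)]$, which involves only the frequencies $0<|m|\le q/2$.

Let $m\ge1$, and let $l$ be the integer nearest to $m\alpha$. Then
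$$1\le|l^2+lm-m^2|=|l-m\alpha|\,|l-m\alpha+\sqrt5\,m|\le3m\|m\alpha\|.$$
Let $\beta\in\{\alpha_q,\alpha_{q'}\}$ and $m\le q/2$. Then $m|\beta-\alpha|\le1/(4m)$, so $\|m\beta\|\ge1/(12m)$.

Consequently, for $1\le T\le q/2$, the points $m\beta$ with $0\le m\le T$ are $1/(12T)$-separated in $\mathbb T$. Hence $\sum_{1\le m\le T}\|m\beta\|^{-2}\le CT^2$. A dyadic decomposition yields
$$\sum_{1\le m\le q/2}\frac1{m\|m\beta\|^2}\le Cq.\tag{7}$$

For $0<|m|\le q/2$ put $\zeta=e(-m\alpha_q)$. Then $\zeta^q=1$ and $\zeta\ne1$, so
$$\widehat{\sigma_q}(m)=\frac1q\sum_{t=1}^q\frac{1-\zeta^t}{1-\zeta}=\frac1{1-e(-m\alpha_q)} .$$
The same formula holds for $q'$. Therefore
$$|\widehat{\sigma_{q'}}(m)-\widehat{\sigma_q}(m)|\le\frac{C|m|}{q^2}\big(\|m\alpha_q\|^{-2}+\|m\alpha_{q'}\|^{-2}\big).$$
Divide by $4\pi^2m^2$ and sum over $0<|m|\le q/2$. Since $|\widehat{J_q}|\le1$, the bound (7) gives $[J_q*(\sigma_{q'}-\sigma_q)]\le C/q$. ∎

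The next lemma is where the exponent $1/2$ appears.

**Lemma 7.** For every Fibonacci number $q\ge2$,
$$\|\Phi_q'\|_\infty\le Cq,\qquad\Phi_q(0)=-\tfrac12\log q+O(1),\qquad\min\Phi_q=-\tfrac12\log q+O(1).$$

*Proof.* *The derivative.* For consecutive Fibonacci numbers $q<q'$, write
$$\Phi_{q'}'-\Phi_q'=L_{q'}'*(\sigma_{q'}-\sigma_q)+(L_{q'}'-L_q')*\sigma_q .$$
The first term is $O(q)$ by (5) and Lemma 6. From
$$L_q'(x)=\frac{4\pi\sin\pi x\cos\pi x}{4\sin^2\pi x+q^{-2}}$$
we get $|L_{q'}'(x)-L_q'(x)|\le Cq(1+q\|x\|)^{-3}$. So the second term is also $O(q)$. Summing over the Fibonacci numbers up to $q$ proves the first claim.

*The value at $0$.* Since $L_q(y_k)=L_q(y_{q-k})$, pairing $k$ with $q-k$ gives
$$\Phi_q(0)=L_q(0)+\frac12\sum_{k=1}^{q-1}L_q(y_k)=\frac12L_q(0)+\frac12E_q(0)=-\frac12\log q+O(1).$$

*The minimum.* For $0\le l<q$ put $S_l=\sum_{k=1}^lL_q(y_k)$. Taking $t=l$ and $x=y_l$ in (6), we obtain
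$$\Phi_q(y_l)=\Phi_q(0)+S_l+O(1).\tag{8}$$

Differentiate (6) at $x=0$. The first claim, (4) and the oddness of $L_q'$ show that $|\sum_{k=1}^lL_q'(y_k)|\le Cq$ for all $l<q$. Summation by parts then gives
$$\Big|\sum_{k=1}^lkL_q'(y_k)\Big|\le Cq^2.$$
Now $k\alpha=y_k+k(\alpha-\alpha_q)$ in $\mathbb T$, and $k|\alpha-\alpha_q|\le1/q$. By (3),
$$\sum_{k=1}^lL(k\alpha)\le\sum_{k=1}^lL_q(k\alpha)=S_l+(\alpha-\alpha_q)\sum_{k=1}^lkL_q'(y_k)+O(1)=S_l+O(1).$$

Theorem A now implies $S_l\ge-C$. By (8), $\Phi_q\ge\Phi_q(0)-C$ at every multiple of $1/q$. The derivative bound extends this to all of $\mathbb T$, with a larger $C$. ∎

## 5. Choosing the points

We construct nested sets whose potentials cancel $\Phi_q$. At each stage we add a cluster of $K$ points near each vertex of a Fibonacci polygon. The centre of mass of each cluster is exactly that vertex.

**Proposition 8.** There are an integer $d\ge1$, a power of two $K$, and finite sets $\emptyset=X_0\subset X_1\subset\cdots\subset\mathbb T$ with the following properties. Put $q_j=F_{3+jd}$, and let $\mu_j$ be the counting measure of $X_j$.

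**(a)** For $j\ge1$ and $q=q_j$, the set $X_j\setminus X_{j-1}$ consists of $Kq$ distinct points $y_k+s_{k,a}$, where $0\le k<q$ and $1\le a\le K$. The real numbers $s_{k,a}$ satisfy
$$|s_{k,a}|\le\frac1q,\qquad\sum_{a=1}^Ks_{k,a}=0 .$$

**(b)** Distinct points of $X_j$ are at distance at least $1/(200Kq_j)$.

**(c)** $[\mu_j+\sigma_{q_j}]\le1/q_j$.

*Proof.* We choose $d$ large, and then $K$ large in terms of $d$. The constants $C$ below do not depend on $d$, $K$ or $j$. From the outset we require $(3/2)^d>800$ and $K\ge2^d$.

For $j=0$ we have $q_0=2$ and $[\sigma_2]\le\frac32\cdot\frac1{12}$, so (b) and (c) hold. Suppose that $X_{j-1}$ has been constructed, and write
$$q=q_j,\qquad\bar q=q_{j-1},\qquad\mu=\mu_{j-1},\qquad H=200K\bar q,\qquad h=\frac1{Kq}.$$
Then $(3/2)^d\le q/\bar q\le2^d$. Hence $H\ge q$ and $1/H>4h$.

*Step 1: a smooth correction.* By (b), a half-open arc of length $1/H$ contains at most one point of $X_{j-1}$. It also contains at most one $y_k$. So Lemma 5 applies to $\mu+\sigma_q$. By (c) and Lemma 6,
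$$[\mu+\sigma_q]\le C/\bar q.\tag{9}$$
Put $w=-J_H*\Gamma*(\mu+\sigma_q)$. This smooth function has mean zero, and
$$\|w\|_\infty\le C/\bar q,\qquad\|w''\|_\infty\le CH,\qquad\|w+\Gamma*(\mu+\sigma_q)\|_\infty\le C/H.\tag{10}$$

*Step 2: splitting into clusters.* Fix a smooth function $\chi$ on $\mathbb R$, supported in $[-1,1]$, with $\sum_{l\in\mathbb Z}\chi(x-l)=1$. Put
$$w_k(s)=\chi(qs)\,w(y_k+s).$$
Taylor's formula gives $\|w'\|_\infty\le2q\|w\|_\infty+\|w''\|_\infty/q$. Hence
$$\|w_k''\|_\infty\le C\big(q^2\|w\|_\infty+\|w''\|_\infty\big)\le CKq\Big(\frac{2^d}K+\Big(\frac23\Big)^d\Big).$$
Choose $d$, and then $K$, so large that the right side is at most $Kq/4$.

Define a density on $[-1/q,1/q]$ by
$$\rho_k(s)=\tfrac12Kq+w_k''(s).$$
It lies between $Kq/4$ and $3Kq/4$. Integration by parts shows that it has mass $K$ and first moment $0$.

Place $\rho_k$ on the *window* $y_k+[-1/q,1/q]\subset\mathbb T$. Almost every point lies in exactly two windows, and the translates of the $w_k$ add up to $w$. So these densities add up to $Kq+w''$ almost everywhere.

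*Step 3: discretization.* Cut each window into $K/2$ consecutive intervals of $\rho_k$-mass $2$. Each such interval $I$ has length between $8h/3$ and $8h$. Its centroid $c_I$ with respect to $\rho_k$ is at distance at least $4h/3$ from both endpoints, because $\rho_k\le3/(4h)$.

Go through all the intervals of all the windows in any order. In $I$ place the two points $c_I\pm\eta_I$, where $\eta_I\in[h/2,h]$. Choose $\eta_I$ so that both points are at distance at least $h/200$ from $X_{j-1}$ and from all points placed so far.

To see that this is possible, note that only points in the arc of length $4h$ centred at $c_I$ matter. That arc contains at most one point of $X_{j-1}$, since $1/H>4h$. It meets at most three windows, and at most three intervals in each. So it contains at most $19$ earlier points. Each of them excludes a set of values of $\eta_I$ of measure at most $4h/200$, and $19\cdot4h/200<h/2$.

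This proves (b). Each pair has the same mass and first moment as $\rho_k$ on $I$, so (a) holds as well.

*Step 4: the error.* Consider $\delta_{c_I-\eta_I}+\delta_{c_I+\eta_I}$ minus the restriction of the density $\rho_k$ to $I$. This signed measure is supported in $I$, has total variation $4$, and has zero mass and zero first moment. It therefore equals $g_I''$, where $g_I$ is continuous, vanishes outside the interior of $I$, and satisfies $|g_I|\le4|I|\le32h$.

The sum $g=\sum_Ig_I$ satisfies $\|g\|_\infty\le64h$, and
$$\mu_j-\mu=Kq+w''+g''$$
as distributions on $\mathbb T$. Thus $\Gamma*(\mu_j-\mu)=w+g-\int g$. By (10),
$$[\mu_j+\sigma_q]\le\frac CH+128h\le\frac{C\,2^d}{Kq}.$$
This is at most $1/q$ if $K$ is large enough, which proves (c). None of the conditions on $d$ and $K$ depends on $j$. ∎

## 6. Ordering the points

We will insert $X_j\setminus X_{j-1}$ in $K$ passes. Each pass takes one point from each cluster, in the order $k=0,\dots,q-1$. The points must be assigned to passes so that their displacements from the $y_k$ do not accumulate in the potential. This is where the centre-of-mass condition is used.

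**Lemma 9.** Let $q\ge2$ be a Fibonacci number, and let $b_0,\dots,b_{q-1}\in[-1,1]$. There are signs $\varepsilon_k=\pm1$ such that
$$\Big|\sum_{k<t}\varepsilon_kb_kL_q'(x-y_k)\Big|\le Cq\qquad(x\in\mathbb T,\ 0\le t\le q).$$

*Proof.* Write $y_k=u_k/q$ with $u_k\in\{0,\dots,q-1\}$. For $i\ge0$ with $16^i\le q$, a *block of level $i$* is a set
$$\{k:\ l\,16^i\le u_k<(l+1)16^i\},\qquad l\in\mathbb Z.$$
List each such block in increasing order of $k$. Cut the list into consecutive *groups* of $4^i$ elements, the last possibly shorter. A block of level $i$ has at most $4^i$ groups.

Form a matrix with one row for each group $G$ of each level $i$. Its entry in column $k$ is $2^{-i}b_k$ if $k\in G$, and $0$ otherwise. Each column has $\ell^1$-norm at most $2$. Theorem B gives signs such that
$$\Big|\sum_{k\in G}\varepsilon_kb_k\Big|\le4\cdot2^i$$
for every group $G$ of level $i$.

The elements $k<t$ of a block of level $i$ form some complete groups and part of one more. So the sum of $\varepsilon_kb_k$ over them has absolute value at most $4^i\cdot4\cdot2^i+4^i\le5\cdot8^i$.

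Suppose an arc contains $\ell$ of the points $y_k$. Their indices form a disjoint union of blocks with $16^i\le\ell$, using at most $60$ blocks of each level. Hence, for every arc $A$ and every $t$,
$$\Big|\sum_{k<t,\ y_k\in A}\varepsilon_kb_k\Big|\le C(1+q|A|)^{3/4}.\tag{11}$$

For $0<u\le1/2$ we have $L_q'(u)=-\int_u^{1/2}L_q''(v)\,dv$. By (2) and (11), the indices $k<t$ with $x-y_k\in(0,1/2]$ modulo $1$ contribute at most
$$C\int_0^{1/2}(1+qv)^{3/4}(v+1/q)^{-2}\,dv\le Cq$$
in absolute value. The remaining indices are treated symmetrically. ∎

**Lemma 10.** Let $q$, $K$ and $s_{k,a}$ be as in Proposition 8(a). For each $k$, the numbers $s_{k,1},\dots,s_{k,K}$ can be relabelled so that
$$\Big|\sum_{k<t}L_q(x-y_k-s_{k,a})-L_q*\lambda_{q,t}(x)\Big|\le CK$$
for all $x\in\mathbb T$, $0\le t\le q$ and $1\le a\le K$.

*Proof.* For a family $\mathcal A=(A_k)_{0\le k<q}$ of sets $A_k\subset\{s_{k,1},\dots,s_{k,K}\}$, put
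$$D(\mathcal A)=\max_{x,t}\Big|\sum_{k<t}\Big(\sum_{s\in A_k}s\Big)L_q'(x-y_k)\Big|.$$
The family of full sets has $D=0$.

Suppose all the $A_k$ have the same even size. Split each into two halves of equal size, and let $\beta_k$ be the difference between the sums of the two halves. Then $|\beta_k|\le K/q$. Apply Lemma 9 with $b_k=q\beta_k/K$. Put the half with sum $\frac12\big(\sum_{s\in A_k}s+\varepsilon_k\beta_k\big)$ into one new family, and the other half into a second. Both new families have
$$D\le\tfrac12D(\mathcal A)+CK.$$

Since $K$ is a power of two, repeated halving produces $K$ families of singletons, each with $D\le2CK$. Label these families $a=1,\dots,K$. The claim now follows from (3). ∎

## 7. Proof of Theorem 2

Fix $d$, $K$ and the sets $X_j$ from Proposition 8, with each stage labelled as in Lemma 10. Implied constants may now depend on the fixed numbers $d$ and $K$.

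Enumerate $\bigcup_jX_j$ as $x_1,x_2,\dots$, taking the stages $j=1,2,\dots$ in order. Within stage $j$, list the points $y_k+s_{k,a}$ by increasing $a$, and for each $a$ by increasing $k$. Put $z_n=e(x_n)$.

Every $n\ge1$ can be written uniquely as
$$n=|X_{j-1}|+(a-1)q+t,\qquad j\ge1,\quad q=q_j,\quad1\le a\le K,\quad0\le t<q .$$
We have $q_{j-1}/2\le n\le3Kq$, so $n\asymp q$. Let
$$U(x)=\sum_{i\le n}L_q(x-x_i).$$
This sum has three parts, each of which we estimate uniformly in $x$.

1. **The earlier stages.** By (9), $[\mu_{j-1}+\sigma_q]=O(1/q)$, and this measure has mass $O(q)$. So (5) gives $L_q*\mu_{j-1}(x)=-\Phi_q(x)+O(1)$.

2. **The completed passes of stage $j$.** There are fewer than $K$ of them. By Lemma 10 and (4), each contributes $E_q(x)+O(1)=O(1)$.

3. **The current pass.** By Lemma 10, (6) and (4), it contributes $\Phi_q(x)-\Phi_q(x-y_t)+O(1)$.

Adding the three parts, we obtain
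$$U(x)=-\Phi_q(x-y_t)+O(1).\tag{12}$$
By (1), (12) and Lemma 7,
$$\log M_n=\max U+O(1)=-\min\Phi_q+O(1)=\tfrac12\log n+O(1).$$

It remains to estimate $|p_n(z_{n+1})|$. We have $x_{n+1}=y_t+s_{t,a}$ with $|s_{t,a}|\le1/q$. So (12) and Lemma 7 give
$$U(x_{n+1})=-\Phi_q(s_{t,a})+O(1)=\tfrac12\log n+O(1).$$
The points $x_1,\dots,x_{n+1}$ lie in $X_j$, so they are $1/(200Kq)$-separated. Also $0\le L_q(u)-L(u)\le(q\|u\|)^{-2}$. Hence
$$0\le U(x_{n+1})-\log|p_n(z_{n+1})|\le2\sum_{l\ge1}\Big(\frac{200K}l\Big)^2=O(1).$$
Thus $\log|p_n(z_{n+1})|=\frac12\log n+O(1)$, which completes the proof. ∎
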